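\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Wh}{\mathrm{Wh}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{restated}[1]
  {\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\numberwithin{equation}{section}

\begin{document}
\title[Great Picard theorems for open manifolds]
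{Great Picard theorems for quasiregular maps into open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30C65; Secondary 57K30, 58A12.}
\keywords{Quasiregular ellipticity, Whitehead manifold, Great Picard theorem,
bounded cohomology, Betti numbers}

\begin{abstract}
We prove that $\R^3$ is the only contractible $3$-manifold which, for some
Riemannian metric, receives a non-constant quasiregular map from $\R^3$. In
particular, the Whitehead manifold is not quasiregularly elliptic, which answers
a question of Pankka, Rajala and Wu. The result is obtained in the stronger form
of a Great Picard theorem. The same tools bound the Betti number $b_{n-2}$ of an
open $K$-quasiregularly elliptic $n$-manifold in terms of $n$ and $K$, and extend
the Bonk--Heinonen theorem to open $4$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a connected, oriented Riemannian $n$-manifold without boundary, and
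let $K\ge1$. A continuous map $f$ of class $W^{1,n}_\loc$ from a domain of $\R^n$
into $N$ is \emph{$K$-quasiregular} if
\[
    |Df|^n\le KJ_f
\]
almost everywhere, where $|Df|$ is the operator norm and $J_f$ the Jacobian. The
manifold $N$ is \emph{$K$-quasiregularly elliptic} if there is a non-constant
$K$-quasiregular map $\R^n\to N$, and \emph{quasiregularly elliptic} if this
holds for some $K$.

Rickman's Picard theorem \cite{Ri80} says that a sphere with too many punctures
is not $K$-quasiregularly elliptic. It has been followed by several obstructions
which depend only on the topology of $N$, and so apply to every metric, complete
or not. The principal ones are collected below; $b_k$ denotes the $k$th real
Betti number.

\begin{thm}\label{thm:known}
Let $N$ be a $K$-quasiregularly elliptic $n$-manifold.
\begin{enumerate}[label=(\roman*)]
\item (Holopainen--Rickman \cite{HR}) $N$ has at most $q(n,K)$ ends.
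\item (Pankka--Rajala \cite{PR}, after Varopoulos) Every finitely generated
subgroup of $\pi_1(N)$ has polynomial growth of order at most $n$.
\item (Bonk--Heinonen \cite{BH}, Prywes \cite{Pr}) If $N$ is closed, then its
Betti numbers are bounded in terms of $n$ and $K$, and in fact
$b_k(N)\le\binom nk$.
\end{enumerate}
\end{thm}

None of these results restricts contractible manifolds. The classical example of
a contractible $3$-manifold other than $\R^3$ is the \emph{Whitehead manifold}
$W=\S^3\setminus\Wh$, where $\Wh$ is the Whitehead continuum. Pankka, Rajala and
Wu \cite[Section 1]{PRW} asked whether $W$ is quasiregularly elliptic for some
Riemannian metric. They ruled out maps $\R^3\to W$ of bounded length distortion,
as well as proper quasiregular maps. To our knowledge, the general case has
remained open.

In this paper, we answer the question, and do so for all contractible
$3$-manifolds at once.

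\begin{thm}\label{thm:little}
A contractible, quasiregularly elliptic Riemannian $3$-manifold is homeomorphic
to $\R^3$. In particular, for every Riemannian metric on $W$, all quasiregular
maps $\R^3\to W$ are constant.
\end{thm}

We deduce this from a result of Great Picard type. Throughout the paper,
\[
    \Omega=\{x\in\R^n:|x|>1\}.
\]

\begin{thm}\label{thm:great}
Let $N$ be a contractible Riemannian $3$-manifold which is not homeomorphic to
$\R^3$. Then every quasiregular map $f\colon\Omega\to N$ has a limit
$\lim_{x\to\infty}f(x)\in N$.
\end{thm}

A second question left open in \cite{PRW} concerns the decomposition space
$\S^3/\Wh$ with a Semmes metric; we refer to that paper for the definitions. It
is settled as well.

\begin{cor}\label{cor:semmes}
For every Semmes metric $d$ on $\S^3/\Wh$, there is no non-constant quasiregular
map $\R^3\to(\S^3/\Wh,d)$.
\end{cor}

Our tools also apply to the question of whether compactness can be dropped from
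the Bonk--Heinonen bound. Such a bound would contain both Rickman's theorem and
Theorem \ref{thm:known}~(i). Parts (i) and (ii) control $b_1$ and $b_{n-1}$, so
the first unknown case is $b_2$ in dimension four. We say that
$f\colon\Omega\to N$ has an \emph{essential singularity} if it has no limit at
infinity in the one-point compactification $N\cup\{\infty\}$.

\begin{thm}\label{thm:betti}
Let $N$ be an open $n$-manifold, $n\ge3$. Suppose that $N$ is $K$-quasiregularly
elliptic, or that some $K$-quasiregular map $\Omega\to N$ has an essential
singularity. Then
\begin{enumerate}[label=(\roman*)]
\item $b_1(N)\le n$;
\item the natural map $H^k_c(N)\to H^k(N)$ has rank at most $\binom nk$ for all
$k$;
\item $b_{n-1}(N)$ and $b_{n-2}(N)$ are bounded in terms of $n$ and $K$.
\end{enumerate}
In particular, if $n\le4$, then $\dim H^*(N)$ is bounded in terms of $K$.
\end{thm}

The main novelty here is the bound on $b_{n-2}$. For example, let
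$X\subset\S^n$, $n\ge4$, be a connected polygonal graph. Its complement is simply
connected and has one end, but $b_{n-2}(\S^n\setminus X)=b_1(X)$. Hence, if $X$
has sufficiently many independent cycles, no metric makes $\S^n\setminus X$
$K$-quasiregularly elliptic. Earlier Great Picard theorems for manifold targets
are due to Holopainen and Pankka \cite{HoP} for the number of ends, and to Pankka
\cite{Pa} for the cohomology of closed manifolds. We do not obtain a bound on
$b_k(N)$ for $2\le k\le n-3$.

\subsection{The main ideas of the proof}

The argument has three components. The first is common to all of our results.

\subsubsection{Collapsing behind a good hypersurface}

In their Great Picard theorem for quasiregular values, Kangasniemi and Zhu
\cite{KZ} deal with the hole in $\Omega$ in two ways. They use cut-off functions
on annuli around it, where the inner boundary contributes only a bounded error.
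They also use Morrey's inequality on slices to find a sphere on which the map is
almost constant, and then collapse the map inside that sphere
\cite[Lemma 5.2 and Proposition 1.6]{KZ}.

We adopt the first device, and move the second from the domain to the target. The
weighted counting functions of $f$ are locally almost constant in the sense of
$W^{1,n}$, which is a form of the equidistribution theorem of Mattila and Rickman
\cite{MR}. This gives no pointwise control, as $f$ may omit points. It does give
uniform control on a good hypersurface around any compact set, and we collapse
the function to a constant behind that hypersurface. The outcome is a supply of
cut-off functions on $N$ whose energy bounds do not involve the geometry of $N$.

\subsubsection{Partitions of unity with small energy}

Let $E\subset N$ be a domain with universal cover $\widetilde E$ and deck group
$\Gamma$, and let $\Gamma$ act on a set $\V$. A \emph{$\V$-partition} is a
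locally finite partition of unity $\Phi=(\Phi_v)_{v\in\V}$ on $\widetilde E$ by
locally Lipschitz functions, such that $\Phi_{gv}(gz)=\Phi_v(z)$ for all
$g\in\Gamma$. The function $|D\Phi|=\sum_v|\nabla\Phi_v|$ descends to $E$. Given
$f\colon\Omega\to N$ and a compact set $C\subset N$, we write
\[
    Y(C)=\{x\in\R^n:|x|\le3\}\cup f^{-1}(C).
\]

\begin{prop}\label{prop:partition}
Let $N$ be open, $n\ge3$, and let $f\colon\Omega\to N$ be quasiregular with an
essential singularity. Let $C\supset f(\{2\le|x|\le3\})$ be a compact set such
that $E=N\setminus C$ is connected, and suppose that every sphere centered at a
point of $Y(C)$ meets $Y(C)$. Then for each $\eps>0$ there is a compact set
$C_\eps\supset C$ with the following property: for every compact
$Z\subset N\setminus C_\eps$, some $\Gamma$-partition $\Phi$ satisfies
$\int_Z|D\Phi|^n\le\eps$.
\end{prop}

The map $f$ need not lift to $\widetilde E$ over $f^{-1}(E)$, but it does lift on
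each Whitney ball of $\R^n\setminus Y(C)$. We average these local lifts, and
control the result with Hardy's inequality. Gromov's smoothing method \cite{Gr}
then shows that bounded cohomology classes are small near infinity. In degree
two, this exhausts a contractible $N$ by solid tori. In degree three, it excludes
the hyperbolic pieces which must lie between these tori unless $N$ is $\R^3$. The
route through tori and hyperbolic pieces is modeled on the work of Bargagnati and
Frigerio \cite{BF} on simplicial volume.

\subsubsection{The hunting lemma and periods at infinity}

Theorem \ref{thm:betti}~(ii) follows from the rescaling method of Prywes
\cite{Pr} and Heikkil\"a and Pankka \cite{HeP}. That method does not see
compactly supported classes which are exact. They are handled by the following
result.

\begin{prop}\label{prop:kernel}
Let $N$ be open, $n\ge3$, and let $f\colon\Omega\to N$ be $K$-quasiregular with
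an essential singularity. Then for $k=1,2$, the dimension of the kernel of
$H^k_c(N)\to H^k(N)$ is bounded in terms of $n$ and $K$.
\end{prop}

Here we combine the collapsing step with Rickman's hunting lemma. This produces a
set which separates a given compact set from infinity, and which is covered by
the images of boundedly many balls. The periods of closed $1$-forms near this set
are then confined to boundedly many sets of small doubling, and Freiman's lemma
bounds their rank. Since we fill the hole of $\Omega$ at the level of a scalar
function, our balls may meet the hole, and the classical hunting lemma can be
used in place of \cite[Lemma 4.1]{KZ}.

\subsection{The structure of this paper}

Section \ref{sec:prelim} contains notation and background, and Section
\ref{sec:collapse} develops the collapsing step. We prove Proposition
\ref{prop:partition} in Section \ref{sec:partition}, and apply it to contractible
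$3$-manifolds in Section \ref{sec:three}. Section \ref{sec:cohom} contains the
cohomological estimates, including Proposition \ref{prop:kernel}; it does not
depend on Sections \ref{sec:partition} and \ref{sec:three}. The main theorems are
deduced in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $B(x,r)$ and $S(x,r)$ for open balls and spheres in $\R^n$, and $tB$ for
the concentric dilate of a ball $B$. We set $A(s,t)=\{s\le|x|\le t\}$. The symbol
$\lesssim$ hides a constant that depends only on $n$ and $K$. In contrast, $O(1)$
denotes a quantity which stays bounded along the sequence under consideration,
with a bound that may depend on all fixed data. Cohomology has real coefficients,
and we use Poincar\'e duality in the form $H^{n-k}(N)\cong H^k_c(N)^*$. Covering
spaces carry the lifted metric and orientation.

\subsection{Quasiregular maps}

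Let $f\colon\Omega'\to N$ be a non-constant $K$-quasiregular map on a domain
$\Omega'\subset\R^n$. The following facts are local in nature; see
\cite[Chapters I--II]{Ri93} and \cite[Chapter 14]{HKM}. The map $f$ is discrete
and open, and its multiplicity is bounded on compact sets. Its local index
satisfies $i(x,f)\ge1$. If $V\Subset\Omega'$ is open and $y\notin f(\partial V)$,
then $\deg(f,V,y)$ is the sum of $i(x,f)$ over $x\in V\cap f^{-1}(y)$. If $u$ is
continuous and in $W^{1,n}_\loc(N)$, then $u\circ f\in W^{1,n}_\loc$ and
$|\nabla(u\circ f)|^n\le K(|\nabla u|^n\circ f)J_f$ a.e. If $\beta$ is a smooth
closed $k$-form, then $f^*\beta\in L^{n/k}_\loc$ is weakly closed.

For $\psi\in C_c^\infty(\Omega')$, the \emph{push-forward}
\[
    f_*\psi(y)=\sum_{x\in f^{-1}(y)}i(x,f)\psi(x)
\]
belongs to $C_c(N)\cap W^{1,n}(N)$, and $\int\psi\,f^*\gamma=\int(f_*\psi)\gamma$
for every locally integrable $n$-form $\gamma$. Let $\lambda_f$ denote the least
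singular value of $Df$, so that $0<J_f\le K^{n-1}\lambda_f^n$ a.e. Then, for
a.e.\ $y$ and for all measurable $h\ge0$,
\begin{equation}\label{eq:push}
    |\nabla f_*\psi(y)|\le\sum_{x\in f^{-1}(y)}\frac{|\nabla\psi(x)|}{\lambda_f(x)},
    \qquad
    \int_N\sum_{x\in f^{-1}(y)}\frac{h(x)}{\lambda_f(x)^n}\,dy
    \le K^{n-1}\int_{\Omega'}h.
\end{equation}

We also use that, for $1<p<\infty$, de Rham cohomology may be computed with forms
$\theta$ satisfying $\theta,d\theta\in L^p_\loc$. This follows from the
$L^p$-Poincar\'e lemma of \cite{IL} by the usual sheaf argument.

\begin{lem}\label{lem:transfer}
Let $F\subset N$ be closed and connected, and suppose that $f^{-1}(F)$ has a
compact component. Then $F$ is compact. Moreover, for $1\le k\le n-1$, the closed
$k$-forms supported in $F$ span a subspace of $H^k_c(N)$ of dimension at most
$b_{n-k}(\Omega')$.
\end{lem}

\begin{proof}
A compact component has an open neighborhood $V\Subset\Omega'$ with
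$\partial V\cap f^{-1}(F)=\emptyset$. The degree $\deg(f,V,\cdot)$ equals a
constant $m\ge1$ on $F$, so $F\subset f(\overline V)$ is compact. Let $\alpha$ be
a closed $k$-form supported in $F$, and let $\beta$ be a closed $(n-k)$-form.
Then
\[
    m\int_N\alpha\wedge\beta=\int_V f^*\alpha\wedge f^*\beta .
\]
The form $1_Vf^*\alpha$ is weakly closed and compactly supported. Mollifying it,
we see that the right side vanishes when $f^*\beta$ is exact. Thus the forms
$\alpha$ annihilate a subspace of $H^{n-k}(N)$ of codimension at most
$b_{n-k}(\Omega')$, and duality gives the claim.
\end{proof}

\subsection{Oscillation, Hardy's inequality, and the hunting lemma}

Morrey's inequality on spheres gives Gehring's oscillation estimate: if
$w\in W^{1,n}(B(x,r))$ is continuous, then
\begin{equation}\label{eq:osc}
    \int_0^r\Bigl(\osc_{S(x,t)}w\Bigr)^n\frac{dt}t
    \lesssim\int_{B(x,r)}|\nabla w|^n.
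\end{equation}

\begin{lem}\label{lem:hardy}
Let $Y\subset\R^n$ be closed and non-empty, and suppose that every sphere
centered on $Y$ meets $Y$. Then every $w\in W^{1,n}(\R^n)$ with compact support
in $\R^n\setminus Y$ satisfies
\[
    \int\frac{|w(x)|^n}{\dist(x,Y)^n}\,dx\lesssim\int|\nabla w|^n.
\]
\end{lem}

\begin{proof}
By a theorem of Lewis \cite{Le}, it suffices that $Y$ is uniformly $n$-fat. This
means that $\int|\nabla\psi|^n\gtrsim1$ whenever $x\in Y$,
$\psi\in C_c^\infty(B(x,2r))$, and $\psi\ge1$ on $Y\cap\overline B(x,r)$. If
$\psi\ge1/2$ on $S(x,t)$ for some $t\in(r/2,r)$, this follows from the capacity
of a spherical ring. Otherwise $\psi$ oscillates by at least $1/2$ on all these
spheres, and \eqref{eq:osc} applies.
\end{proof}

\begin{lem}[Rickman's hunting lemma, {\cite[Lemma 2.1]{BP}}]\label{lem:hunt}
There is a constant $D=D(n)$ with the following property. If $\mu$ is a locally
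finite Borel measure on $\R^n$ without atoms and $\mu(\R^n)=\infty$, then there
are balls $B_j$ such that $\mu(B_j)\to\infty$ and $\mu(8B_j)\le D\mu(B_j)$.
\end{lem}

\section{Counting functions and the collapsing step}\label{sec:collapse}

In Sections \ref{sec:collapse}--\ref{sec:cohom}, $N$ is an open manifold of
dimension $n\ge3$, and $f\colon\Omega\to N$ is non-constant and $K$-quasiregular.
For a \emph{test function} $\phi\in C_c^\infty(\Omega,[0,1])$, we set
\[
    P\phi=\bigl(f_*(\phi^n)\bigr)^{1/n}.
\]
We write $P_F$ for the same operator associated with another quasiregular map
$F$. The next lemma holds for $P_F$ as well.

\begin{lem}\label{lem:P}
We have $P\phi\in C_c(N)\cap W^{1,n}(N)$ and
$\|\nabla P\phi\|_n\lesssim\|\nabla\phi\|_n$. If $u\in W^{1,n}_\loc(N)$ is
continuous, then
\begin{equation}\label{eq:pull}
    \int_\Omega\phi^n|\nabla(u\circ f)|^n\le K\int_N(P\phi)^n|\nabla u|^n .
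\end{equation}
\end{lem}

\begin{proof}
Let $\rho(y)^n=\sum_{x\in f^{-1}(y)}|\nabla\phi(x)|^n/\lambda_f(x)^n$. By
\eqref{eq:push} and H\"older's inequality,
$|\nabla f_*(\phi^n)|\le n(P\phi)^{n-1}\rho$ and
$\|\rho\|_n\lesssim\|\nabla\phi\|_n$. Hence the gradient of
$(f_*(\phi^n)+t)^{1/n}$ is bounded by $\rho$ for all $t>0$, and we let $t\to0$.
The estimate \eqref{eq:pull} is the chain rule followed by a change of variables.
\end{proof}

\subsection{Good hypersurfaces}

Fix a smooth, compactly supported $n$-form $\omega\ge0$ on $N$ with
$\int\omega=1$, and define the average
\[
    a(\phi)=\Bigl(\int_N(P\phi)^n\omega\Bigr)^{1/n}
    =\Bigl(\int_\Omega\phi^nf^*\omega\Bigr)^{1/n}.
\]
Part (ii) below is our counterpart of the good radius in \cite[Lemma 5.2]{KZ}.

\begin{lem}\label{lem:good}
Let $C\subset N$ be compact, and let $G_0$ be an open neighborhood of $C$. There
is a constant $c_0$, independent of the test functions, for which the following
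hold.
\begin{enumerate}[label=(\roman*)]
\item $\|P\phi-a(\phi)\|_{L^n(C)}\le c_0\|\nabla\phi\|_n$ for every test function
$\phi$.
\item For any two test functions $\phi_1,\phi_2$, there is an open set $G$ with
$C\subset G\Subset G_0$ such that, everywhere on $\partial G$,
\[
    |P\phi_1-a(\phi_1)|+|P\phi_2-a(\phi_2)|
    \le c_0\bigl(\|\nabla\phi_1\|_n+\|\nabla\phi_2\|_n\bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\sigma\in C_c^\infty(G_0)$ with $\sigma=1$ on $C$, and a smooth domain
$G_1\Subset N$ containing $\spt\sigma\cup\spt\omega$. If $\bar a$ is the mean of
$P\phi$ over $G_1$, then $|a(\phi)-\bar a|\le\|P\phi-\bar a\|_{L^n(\omega)}$. The
Poincar\'e inequality and Lemma \ref{lem:P} therefore bound
$\|P\phi-a(\phi)\|_{W^{1,n}(G_1)}$ by a constant times $\|\nabla\phi\|_n$. This
proves (i).

By Sard's theorem, there is a compact interval $I\subset(0,1)$ of regular values
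of $\sigma$. Then $\sigma^{-1}(I)$ is a product of $I$ and a closed
$(n-1)$-manifold. By Fubini's theorem, both functions $P\phi_i-a(\phi_i)$ have
controlled $W^{1,n}$-norm on some slice $\sigma^{-1}(t)$. Morrey's inequality on
this slice gives (ii) with $G=\{\sigma>t\}$.
\end{proof}

Suppose that $u_0\ge0$ lies in $C_c(N)\cap W^{1,n}(N)$, that $G\Subset N$ is
open, and that $u_0>1$ on $\partial G$. The \emph{collapse of $u_0$ over $G$} is
the function
\[
    u=1\ \text{ on }G,\qquad u=\min(u_0,1)\ \text{ on }N\setminus G.
\]
It equals $1$ near $\partial G$. Hence it lies in $C_c(N)\cap W^{1,n}(N)$, and
$|\nabla u|\le|\nabla u_0|$.

\subsection{The pull-back measure}

Fix a smooth function $\vartheta\colon\R^n\to[0,1]$ which vanishes for $|x|\le2$
and equals $1$ for $|x|\ge3$. Then $\mu=\vartheta^nf^*\omega$ is a locally finite
measure on $\R^n$ without atoms.

\begin{lem}\label{lem:finite}
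If $\mu(\R^n)<\infty$ for some choice of $\omega$, then $f$ has a limit in
$N\cup\{\infty\}$.
\end{lem}

\begin{proof}
If $f$ does not tend to $\infty$, then $f(x_j)\to y\in N$ for some
$x_j\to\infty$. Let $G_0$ be an open neighborhood of $y$, and let $C\subset G_0$
be a compact neighborhood of $y$. For $R>3$ and $R'>R^2$, take a logarithmic
cut-off $\phi$ which is supported in $\{|x|>R\}$ and equals $1$ on $A(R^2,R')$.
We can arrange that $\|\nabla\phi\|_n\to0$ as $R\to\infty$, uniformly in $R'$.
Also $a(\phi)^n\le\mu(\{|x|>R\})\to0$.

Hence, for a large fixed $R$ and every $R'$, Lemma \ref{lem:good} provides
$C\subset G\Subset G_0$ with $P\phi<1$ on $\partial G$. The set $f(A(R^2,R'))$ is
connected, $P\phi\ge1$ on it, and it meets $C$ when $R'$ is large. It therefore
lies in $G$. Thus $f(x)\in G_0$ for $|x|\ge R^2$, and so $f(x)\to y$.
\end{proof}

For a ball $B=B(x_0,r)$ and $\psi\in C_c^\infty(\R^n,[0,1])$, let
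$\psi_B(x)=\vartheta(x)\psi((x-x_0)/r)$. This is a test function, and
$\|\nabla\psi_B\|_n\le\|\nabla\psi\|_n+\|\nabla\vartheta\|_n$ whether or not $B$
meets the hole. Fix $\eta\in C_c^\infty(B(0,2),[0,1])$ with $\eta=1$ on $B(0,1)$,
and $\eta'\in C_c^\infty(B(0,8),[0,1])$ with $\eta'=1$ on $B(0,4)$. Then
$\eta_B\le\eta_B'$, and
\begin{equation}\label{eq:eta}
    \|\nabla\eta_B\|_n+\|\nabla\eta_B'\|_n\lesssim1,\qquad
    a(\eta_B)^n\ge\mu(B),\qquad a(\eta_B')^n\le\mu(8B).
\end{equation}
As a first use of collapsing, we recover the conformal parabolicity of $N$.

\begin{lem}\label{lem:parabolic}
Suppose that $f$ has an essential singularity. For every compact $C\subset N$ and
every $\eps>0$, there is $\chi\in C_c^\infty(N,[0,1])$ with $\chi=1$ near $C$ and
$\int|\nabla\chi|^n\le\eps$.
\end{lem}

\begin{proof}
Let $B=B(0,R)$ and $a=a(\eta_B)$. By Lemma \ref{lem:finite}, $a\to\infty$ as
$R\to\infty$. For large $R$, Lemma \ref{lem:good} gives $G\supset C$ with
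$P\eta_B>a/2$ on $\partial G$. The collapse $u$ of $2P\eta_B/a$ over $G$
satisfies $\int|\nabla u|^n\lesssim a^{-n}$, and it remains to mollify.
\end{proof}

\section{Proof of Proposition \ref{prop:partition}}\label{sec:partition}

Write $Y=Y(C)$ and $d_Y=\dist(\cdot,Y)$, and let $\pi\colon\widetilde E\to E$ be
the universal covering. It suffices to achieve $\int_Z|D\Phi|^n\lesssim\eps$. Let
$\chi$ be given by Lemma \ref{lem:parabolic}, and put $C_\eps=\spt\chi$. Fix a
compact set $Z\subset N\setminus C_\eps$. Let $\phi=\eta_{B(0,R)}$ and
$a=a(\phi)$, so that $a\to\infty$ as $R\to\infty$.

\subsection{The Hardy estimate}

Since $f(A(2,3))\subset C$, the function $w=\phi\cdot(1-\chi\circ f)$ has compact
support in $\R^n\setminus Y$. By Lemma \ref{lem:hardy}, \eqref{eq:pull} and Lemma
\ref{lem:good}~(i), all large $R$ satisfy
\[
    \int\frac{w^n}{d_Y^n}
    \lesssim\int|\nabla\phi|^n+\int_N(P\phi)^n|\nabla\chi|^n
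    \lesssim\eps a^n.
\]
For $y\in E$, the set $f^{-1}(y)\cap\spt\phi$ is disjoint from $Y$, and we define
\[
    \rho(y)^n=\sum_{x\in f^{-1}(y)\cap\spt\phi}\frac1{\lambda_f(x)^n}
    \Bigl(\frac{\phi(x)}{d_Y(x)}+|\nabla\phi(x)|\Bigr)^n .
\]
We have $w=\phi$ on $f^{-1}(Z)$, so \eqref{eq:push} gives
\begin{equation}\label{eq:rho}
    \int_Z\rho^n\lesssim\eps a^n .
\end{equation}

\subsection{Averaging the local lifts}

Take a Whitney partition of unity $(\psi_\nu)$ on $\R^n\setminus Y$. It is
locally finite, each $\psi_\nu$ is smooth with compact support in a ball
$U_\nu\subset\R^n\setminus Y$, and $\sum_\nu|\nabla\psi_\nu|\lesssim1/d_Y$. Since
$f(U_\nu)\subset E$, we may choose lifts $F_\nu\colon U_\nu\to\widetilde E$ of
$f$. Set
\[
    p=\sum_\nu(F_\nu)_*(\psi_\nu\phi^n).
\]
Each term has compact support, and over a compact subset of $E$ only finitely
many terms are non-zero. Writing $m=(P\phi)^n$, we have
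$\sum_{z\in\pi^{-1}(y)}p(z)=m(y)$ for $y\in E$. By \eqref{eq:push} and H\"older's
inequality,
\[
    s(y):=\sum_{z\in\pi^{-1}(y)}|\nabla p(z)|\lesssim m(y)^{(n-1)/n}\rho(y).
\]

We next normalize $p$. Fix a smooth $\Gamma$-partition $\Phi^0$, independent of
$R$; one is obtained by lifting a fine partition of unity from $E$. Let
$\widehat m=\max(m,a^n/2)$. For $g\in\Gamma$, $z\in\widetilde E$ and $y=\pi(z)$,
define
\[
    \Phi_g(z)=\frac{p(g^{-1}z)}{\widehat m(y)}
    +\Bigl(1-\frac{m(y)}{\widehat m(y)}\Bigr)\Phi^0_g(z).
\]
This is an equivariant, locally finite partition of unity by continuous
$W^{1,n}_\loc$-functions. Since $|\nabla\widehat m|\le|\nabla m|\le s$ and
$m\le\widehat m$, we obtain
\[
    |D\Phi|\le\frac{4s}{\widehat m}+1_{\{m<a^n/2\}}|D\Phi^0|
    \lesssim\frac\rho a+1_{\{m<a^n/2\}}|D\Phi^0|.
\]
By Lemma \ref{lem:good}~(i), the measure of $Z\cap\{m<a^n/2\}$ tends to zero as
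$R\to\infty$. Together with \eqref{eq:rho}, this gives
$\int_Z|D\Phi|^n\lesssim\eps$ for large $R$.

Finally, we mollify $\Phi$ in evenly covered charts of $E$, using the same kernel
on all sheets, and glue the results with a partition of unity on $E$. This
preserves equivariance, local finiteness and the identity $\sum_g\Phi_g=1$. Up to
the action of $\Gamma$, only finitely many functions and charts are involved over
$Z$, so the change in $\int_Z|D\Phi|^n$ can be made arbitrarily small. The
proposition is proved. \qed

\section{Contractible $3$-manifolds}\label{sec:three}

In this section, $N$ is a contractible $3$-manifold not homeomorphic to $\R^3$.
All submanifolds are smooth. For the standard results on $3$-manifolds used
below, see \cite{AFW,Ha}.

\subsection{Cores and the sphere condition}

The manifold $N$ has one end, and every closed connected surface in $N$ bounds a
unique compact domain. By Perelman's solution of the Poincar\'e conjecture, $N$
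is irreducible. An increasing union of open $3$-cells is a $3$-cell \cite{Br}, so
some compact subset of $N$ lies in no ball. We call a compact connected
$3$-dimensional submanifold $C\subset N$ a \emph{core} if it lies in no ball and
$N\setminus C$ is connected. Every compact set is contained in a core. Cores have
the following two properties.

\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\pi_2(N\setminus C)=0$. Indeed, an embedded sphere in
$N\setminus C$ bounds a ball, which cannot contain $C$ and hence misses $C$. The
sphere theorem then applies.
\item\label{C2} If a compact domain $T\supset C$ is bounded by a torus, then $T$
is a solid torus. Indeed, $\partial T$ is compressible in $N$, and a compressible
torus in an irreducible manifold bounds a solid torus or lies in a ball. In the
second case, the ball would contain $T$.
\end{enumerate}

\begin{lem}\label{lem:spheres}
Suppose that $f\colon\Omega\to N$ has no limit in $N$ at infinity. Then $f$ has
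an essential singularity, and there is a compact set $C_*$ such that every core
$C\supset C_*$ satisfies the assumptions of Proposition \ref{prop:partition}.
\end{lem}

\begin{proof}
The set $f(\{|x|>3\})$ is not relatively compact. Otherwise we could choose
$\omega$ supported outside it, and Lemma \ref{lem:finite} would give a limit in
$N$.

A $2$-cycle in $N\setminus\{y\}$ has a winding number around $y$, namely its
class in $H_2(N\setminus\{y\};\Z)\cong\Z$. For smooth $V\Subset\Omega$, the
winding number of $f|_{\partial V}$ is $\deg(f,V,y)$. The winding number of
$f|_{S(0,3)}$ vanishes outside a compact set. We may thus choose $x_0$ with
$|x_0|>3$ such that it is defined and zero at $f(x_0)$. Let
$C_*=f(A(2,|x_0|))$, and let $C\supset C_*$ be a core. Then $Y(C)$ contains
$B_0=\overline B(0,|x_0|)$.

Suppose that $B$ is a ball centered at $x\in Y(C)$ whose boundary misses $Y(C)$.
By \ref{C1}, $f|_{\partial B}$ has winding number zero around every point of $C$.
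If $B_0\cap\overline B=\emptyset$, then $f(x)\in C$ and $\deg(f,B,f(x))=0$.
Otherwise $B_0\subset B$, and $\deg(f,B\setminus\overline B(0,3),f(x_0))=0$. Both
alternatives contradict the positivity of the local index. Hence all spheres
centered on $Y(C)$ meet $Y(C)$. In particular $f^{-1}(C)$ is unbounded, so $f$
does not tend to $\infty$.
\end{proof}

\subsection{Bounded cocycles}

We recall the smoothing construction of \cite[Section 2.4]{Gr}. Let $C$ be a
core, $E=N\setminus C$, and let $\Gamma=\pi_1(E)$ act on a set $\V$. Let
$\kappa\colon\V^{k+1}\to\R$ be a bounded, alternating, $\Gamma$-invariant
cocycle. For a $\V$-partition $\Phi$, set
\[
    \kappa(\Phi)=\sum_{v_0,\dots,v_k}\kappa(v_0,\dots,v_k)\,
    \Phi_{v_0}\,d\Phi_{v_1}\wedge\dots\wedge d\Phi_{v_k}.
\]
We may view $\Phi$ as an equivariant map into the full simplicial complex on
$\V$. Then $\kappa(\Phi)$ is the pull-back of the Whitney form of $\kappa$, which
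is closed and has integral $\kappa(\sigma)$ over each $k$-simplex $\sigma$. Hence
$\kappa(\Phi)$ descends to a weakly closed form on $E$, and
\begin{equation}\label{eq:smoothing}
    |\kappa(\Phi)|\le\|\kappa\|_\infty|D\Phi|^k .
\end{equation}
If $\Psi$ is another $\V$-partition, the linear homotopy from $\Phi$ to $\Psi$
shows that $\kappa(\Phi)-\kappa(\Psi)$ is exact. The primitive has compact
support if $\Phi=\Psi$ outside the preimage of a compact subset of $E$.

\begin{lem}\label{lem:tori}
Suppose that $f\colon\Omega\to N$ has no limit in $N$ at infinity. Then every
compact subset of $N$ lies in a solid torus.
\end{lem}

\begin{proof}
Let $C\supset C_*$ be a core, and let $\sigma\in H_2(E;\Z)$ be the class of a
parallel copy of $\partial C$. It has winding number one around the points of
$C$. We claim that the $\ell^1$-seminorm of $\sigma$ in $H_2(E;\R)$ is zero. By
duality \cite[Section 1.1]{Gr}, it suffices to show that every bounded
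cohomology class of $E$ vanishes on $\sigma$.

The open $3$-manifold $E$ is aspherical by \ref{C1}. In particular $\Gamma$ is
torsion-free, and every $\Gamma$-partition descends to a classifying map of $E$.
Thus a bounded class of degree two is given by a bounded alternating invariant
cocycle $\kappa$ on $\Gamma$, and its image in $H^2(E)$ is represented by
$\kappa(\Phi)$ for every $\Gamma$-partition $\Phi$. Let $\eps>0$. By Lemma
\ref{lem:parabolic}, there is $\chi\in C_c^\infty(N)$ with $\chi=1$ near $C_\eps$
and $\|\nabla\chi\|_3\le1$. Apply Proposition \ref{prop:partition} with
$Z=\spt d\chi$. By \eqref{eq:smoothing} and H\"older's inequality,
\[
    |\langle[\kappa],\sigma\rangle|=\Bigl|\int_Ed\chi\wedge\kappa(\Phi)\Bigr|
    \le\|\kappa\|_\infty\,\eps^{2/3}.
\]
The claim follows.

Consequently, the parallel copy of $\partial C$ has $\ell^1$-seminorm less than
$2$ in some compact submanifold of $E$. By Gabai's theorem
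\cite[Corollary 6.18]{Ga}, the $\ell^1$-seminorm on the second homology of a
compact oriented $3$-manifold is twice the Thurston norm. The latter is an
integer on integral classes. Hence $\sigma$ is represented by disjoint embedded
spheres and tori in $E$. One of these surfaces has non-zero winding number around
$C$, and so bounds a compact domain containing $C$. It is a torus by \ref{C1},
and the domain is a solid torus by \ref{C2}.
\end{proof}

\subsection{Hyperbolic pieces}

Let $T\subset\intr T'$ be solid tori in $N$ which are cores. The shell
$T'\setminus\intr T$ is irreducible, by the argument for \ref{C1}. Its boundary
is incompressible, because the solid torus is the only irreducible manifold with
a compressible boundary torus. By the JSJ decomposition and Thurston's
hyperbolization theorem, the shell splits along incompressible tori into Seifert
pieces and \emph{hyperbolic pieces}. The interior of a hyperbolic piece $M$ has a
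complete hyperbolic metric of finite volume, which we denote by $\vol(M)$. The
next lemma is known, cf.\ \cite{BF}, and we include a short proof.

\begin{lem}\label{lem:piece}
If $T$ is null-homotopic in $T'$, then $T'\setminus\intr T$ has a hyperbolic
piece.
\end{lem}

\begin{proof}
All tori in $N$ separate, so the dual graph of the decomposition is a tree.
Following the path from $\partial T$ to $\partial T'$ and using \ref{C2}, we find
solid tori $T=V_0\subset\dots\subset V_m=T'$ such that $\partial V_{j-1}$ and
$\partial V_j$ lie in the boundary of one piece $S_j$. It suffices to show that
$H_1(V_{j-1};\Z)\to H_1(V_j;\Z)$ is non-zero whenever $S_j$ is Seifert fibered.

Suppose first that the fibers on $\partial V_{j-1}$ are meridians of $V_{j-1}$.
Then every regular fiber of $S_j$ links the central circle of $V_{j-1}$ once.
This applies to a fiber on $\partial V_j$, so the circle is not null-homologous
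in $V_j$.

Otherwise, the fibration extends to $S'=S_j\cup V_{j-1}$. If $S'$ had more than
one boundary component, its boundary would be incompressible. Then $V_j$, which
is obtained from $S'$ by attaching further pieces along incompressible tori,
would have incompressible boundary. This is absurd, so $S'=V_j$. A regular fiber
in $V_{j-1}$ now has infinite order in $\pi_1(V_j)\cong\Z$, as required.
\end{proof}

\begin{lem}\label{lem:volume}
Suppose that $f\colon\Omega\to N$ has no limit in $N$ at infinity. Let
$T_0,T_1,\dots$ be an exhaustion of $N$ by solid tori which are cores, with
$C_*\subset T_0$ and $T_i\subset\intr T_{i+1}$. If $M_i$ is a hyperbolic piece of
$T_{i+1}\setminus\intr T_i$ for each $i$, then $\vol(M_i)\to0$.
\end{lem}

\begin{proof}
Let $E=N\setminus T_0$ and $M=M_i$, where $i\ge1$. We first extend the volume
cocycle of $M$ to $\Gamma=\pi_1(E)$, by the tree construction of \cite{BBF}. The
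piece $M$ and its boundary tori are $\pi_1$-injective in $E$. The lifts of these
tori are therefore planes, which cut $\widetilde E$ into chambers, and the dual
graph is a tree. Let $\V$ be the set of those chambers which do not lie over $M$.

Each chamber $\widetilde M$ over $M$ is a copy of hyperbolic space with disjoint
horoballs removed, so its boundary planes determine distinct ideal points. For
$v\in\V$, let $e_{\widetilde M}(v)$ be the ideal point of the plane through which
the path in the tree from $\widetilde M$ to $v$ begins. Set
\[
    \kappa(v_0,\dots,v_3)=\sum_{\widetilde M}
    \Vol\bigl(e_{\widetilde M}(v_0),\dots,e_{\widetilde M}(v_3)\bigr),
\]
where $\Vol$ is the signed volume of an ideal tetrahedron. A term vanishes unless
$\widetilde M$ separates $v_0,\dots,v_3$ pairwise, and at most one vertex of a
tree does so. Thus $\kappa$ is an alternating invariant cocycle, and
$\|\kappa\|_\infty\le\mathbf v$, the maximal volume of an ideal tetrahedron.

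We next define a $\V$-partition $\Psi^0$. On each chamber $v\in\V$, let
$\Psi^0_v=1$. Triangulate $M$, and label the vertices in each $\widetilde M$
equivariantly by chambers adjacent to $\widetilde M$. A vertex on a boundary
plane receives the chamber across that plane. Extend $\Psi^0$ linearly over the
simplices according to these labels. Then $\kappa(\Psi^0)$ is supported in $M$,
and its integral is the sum of the signed volumes of the ideal tetrahedra given
by the labels. These form a degree one ideal triangulation of $M$, so the sum is
the hyperbolic volume; see \cite[Section 6.5]{Th} and \cite{NY}. It follows that
\begin{equation}\label{eq:volume}
    \int_E\kappa(\Psi)=\vol(M)
\end{equation}
for every $\V$-partition $\Psi$ which agrees with $\Psi^0$ outside the preimage
of a compact subset of $E$.

Now let $\eps>0$, and let $C_\eps$ be given by Proposition \ref{prop:partition}
for $C=T_0$. By Lemma \ref{lem:parabolic}, choose $\chi_1$ equal to $1$ near
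$C_\eps$ with $\int|\nabla\chi_1|^3\le\eps/2$. Let $i$ be so large that $M=M_i$
misses $\spt\chi_1$. Choose $\chi_2$ equal to $1$ near $M\cup\spt\chi_1$, with
the same energy bound. Then $\chi=\chi_2-\chi_1$ takes values in $[0,1]$, has
compact support in $N\setminus C_\eps$, equals $1$ near $M$, and satisfies
$\int|\nabla\chi|^3\le\eps$.

Take a $\Gamma$-partition $\Phi'$ with $\int_{\spt\chi}|D\Phi'|^3\le\eps$. Fix
$v_*\in\V$, and set $\Phi_v=\sum_{gv_*=v}\Phi'_g$. This is a $\V$-partition with
$|D\Phi|\le|D\Phi'|$. Let $\Psi=\chi\Phi+(1-\chi)\Psi^0$. As $\Psi^0$ is locally
constant outside $M$, we have $|D\Psi|\le\chi|D\Phi|+2|\nabla\chi|$. By
\eqref{eq:volume} and \eqref{eq:smoothing},
\[
    \vol(M_i)\le\mathbf v\int_E|D\Psi|^3\le27\,\mathbf v\,\eps
\]
for all large $i$.
\end{proof}

\section{Cohomological estimates}\label{sec:cohom}

We return to a general open $N$, and assume that $f\colon\Omega\to N$ has an
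essential singularity. By Lemma \ref{lem:finite}, we may apply Lemma
\ref{lem:hunt} to $\mu$. For the resulting balls $B_j$, write
$\eta_j=\eta_{B_j}$, $\eta_j'=\eta'_{B_j}$ and $a_j=a(\eta_j)$. By
\eqref{eq:eta},
\begin{equation}\label{eq:doubling}
    a_j\to\infty\qquad\text{and}\qquad a(\eta_j')\le D^{1/n}a_j .
\end{equation}

\subsection{Period coverings}

Let $\tau$ be a closed $\R^d$-valued $1$-form on an open set $E\subset N$, and
let $\Gamma\subset\R^d$ be the countable group generated by its periods. We
regard $\Gamma$ as discrete. Integrating $\tau$ along paths gives a principal
$\Gamma$-covering $\pi\colon\widehat E\to E$ and a function
$h\colon\widehat E\to\R^d$ with
\[
    dh=\pi^*\tau\qquad\text{and}\qquad h(gz)=h(z)+g .
\]
If $E$ is connected, then so is $\widehat E$. The group $\Gamma$ acts
isometrically on $\ell^n(\Gamma)$ by $(g\xi)(g')=\xi(g'+g)$.

\begin{lem}\label{lem:count}
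Let $\xi\in\ell^n(\Gamma)$, let $Z\subset\Gamma$ be finite, and suppose that
$\|\xi\|_{\ell^n(Z)}\ge s>0$. Then
\[
    \#\{g\in\Gamma:\|g\xi-\xi\|\le s/2\}\le(2\|\xi\|/s)^n\,\#Z .
\]
\end{lem}

\begin{proof}
Each such $g$ satisfies $\|g\xi\|_{\ell^n(Z)}\ge s/2$, while
$\sum_{g\in\Gamma}\|g\xi\|^n_{\ell^n(Z)}=\|\xi\|^n\#Z$.
\end{proof}

We also need Freiman's lemma \cite[Lemma 5.13]{TV}: if a finite set
$S\subset\R^d$ has an affine span of dimension $e$, then
$\#(S+S)\ge(e+1)\#S-e(e+1)/2$. Since $\#S\ge e+1$, it follows that
\begin{equation}\label{eq:freiman}
    e\le2\,\#(S+S)/\#S .
\end{equation}

\subsection{Proof of Proposition \ref{prop:kernel}}

Let $k\in\{1,2\}$, and let $\alpha_i=d\tau_i$, $1\le i\le d$, be compactly
supported $k$-forms which are linearly independent in $H^k_c(N)$. We must show
that $d\lesssim1$, and may assume that $d\ge2$.

\smallskip
\emph{Step 1: The choice of a compact set.} Let $C_1$ be a continuum containing
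$\spt\omega$ and the supports of the $\alpha_i$. Since $b_{n-k}(\Omega)\le1<d$,
Lemma \ref{lem:transfer} gives the following.
\begin{enumerate}[label=($*$)]
\item\label{star} If $F\subset N$ is closed and connected, and is non-compact or
contains $C_1$, then $f^{-1}(F)$ has no compact component.
\end{enumerate}
So, for a continuum $C\supset C_1$, every component of $Y(C)$ that does not
contain $\overline B(0,3)$ is unbounded. As $\mu(\R^n)=\infty$, the set $Y(C_1)$
is unbounded, and it therefore has an unbounded component. Choose $R\ge3$ so that
this component meets $\overline B(0,R)$, and fix a continuum
$C\supset C_1\cup f(A(2,R))$. Then all components of $Y=Y(C)$ are unbounded. Put
$E=N\setminus C$.

\smallskip
\emph{Step 2: A separating set.} Let $\delta=D^{-1/n}/2$. By Lemma
\ref{lem:good}~(ii) and \eqref{eq:doubling}, we can fix a large $j$ and an open
set $G$ with $C\subset G\Subset N$ such that
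\[
    u_0:=\frac{P\eta_j}{\delta q}>1\quad\text{on }\partial G,
    \qquad\text{where } q=\max(P\eta_j',1).
\]
Write $B=B_j$, let $r$ be its radius, and let $u$ be the collapse of $u_0$ over
$G$. Since $P\eta_j\le q$, we have
$\delta q|\nabla u|\le|\nabla P\eta_j|+|\nabla P\eta_j'|$. The function
$u\circ f$ equals $1$ on $A(2,3)$. We fill the hole by setting $w=u\circ f$ for
$|x|\ge2$ and $w=1$ for $|x|\le3$. Lemma \ref{lem:P} yields
\begin{equation}\label{eq:w}
    \int_{4B}|\nabla w|^n\le K\int_Nq^n|\nabla u|^n\lesssim1 .
\end{equation}

As $u$ has compact support, finitely many components of $\{u<1/2\}$ are not
relatively compact, and they cover the complement of a compact set. Let $F$ be
the union of their closures. Let $U\Subset N$ be the component of $N\setminus F$
containing $C$, and put $L=\partial U\subset\partial F$. On $L$ we have $u=1/2$,
that is,
\begin{equation}\label{eq:onL}
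    P\eta_j=\delta q/2\qquad\text{on }L.
\end{equation}
In particular $L=f(X)$, where $X=f^{-1}(L)\cap\spt\eta_j\subset2B$.

It suffices to show that, unless $d\lesssim1$, some non-trivial linear
combination $\tau_*$ of the $\tau_i$ vanishes near $L$ if $k=1$, or is exact near
$L$ if $k=2$. Indeed, in the second case we subtract the differential of a
cut-off primitive, so that again $\tau_*=0$ near $L$. Then
$d\tau_*=d(1_U\tau_*)$ is trivial in $H^k_c(N)$, a contradiction.

\smallskip
\emph{Step 3: Boundedly many balls.} Let $x\in X$; note that $|x|>3$. By
\ref{star}, the component of $f^{-1}(F)$ containing $x$ is non-compact. It misses
$A(2,3)$, so it is unbounded. Thus every sphere around $x$ contains a point where
$w\le1/2$. By Step 1, every such sphere of radius greater than $\dist(x,Y)$ also
contains a point where $w=1$. Now \eqref{eq:osc} and \eqref{eq:w} give
$\dist(x,Y)\ge4\varrho r$, where $\varrho=\varrho(n,K)\in(0,1/4)$.

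Cover $X$ by $m\lesssim1$ balls $U_\nu$ of radius $\varrho r$ centered in $X$.
Then $4U_\nu\subset4B\setminus Y$, so $L$ is covered by the $m$ connected open
sets $f(U_\nu)\subset E$. If $k=1$, each $\tau_i$ is constant on each of these
sets, and Step 2 gives $d\le m$. From now on, $k=2$.

\smallskip
\emph{Step 4: An equivariant map.} Let $\pi\colon\widehat E\to E$ be the period
covering of $\tau=(\tau_1,\dots,\tau_d)$. No component of $\widehat E$ is
compact. Choose lifts $F_\nu\colon4U_\nu\to\widehat E$ of $f$, and
$\phi_\nu\in C_c^\infty(4U_\nu,[0,1])$ with $\phi_\nu=1$ on $2U_\nu$ and
$\|\nabla\phi_\nu\|_n\lesssim1$. Define
\[
    p=\Bigl(\sum_\nu(P_{F_\nu}\phi_\nu)^n\Bigr)^{1/n},\qquad
    v=\frac p{q\circ\pi},\qquad \Xi(z)=\bigl(v(gz)\bigr)_{g\in\Gamma}.
\]
Since $\phi_\nu\le\eta'_j$, we have $\|\Xi(z)\|^n\le m$. Also $\Xi(gz)=g\Xi(z)$.
The inequality $(q\circ\pi)|\nabla v|\le|\nabla p|+v\,|\nabla q|\circ\pi$ and
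Lemma \ref{lem:P} give, for each $\nu$,
\[
    \sum_{g\in\Gamma}\int_{2U_\nu}|\nabla(v\circ gF_\nu)|^n
    \le K\int_{\widehat E}(q\circ\pi)^n|\nabla v|^n
    \lesssim\int_{\widehat E}|\nabla p|^n+m\int_N|\nabla q|^n\lesssim1 .
\]
Put $\eps=\delta/24$. We apply \eqref{eq:osc} to each $v\circ gF_\nu$ and sum
over $g$. This yields $\varrho'=\varrho'(n,K)>0$ such that every
$x\in X\cap U_\nu$ is the center of a sphere of radius between $\varrho'r$ and
$\varrho r$ whose image under $\Xi\circ F_\nu$ has diameter at most $\eps$.

Hence $X$ is covered by the interiors of $m'\lesssim1$ closed balls
$\Delta_i\subset2U_{\nu(i)}$, centered in $X$, such that the continua
\[
    Q_i=F_{\nu(i)}(\Delta_i),\qquad \Sigma_i=F_{\nu(i)}(\partial\Delta_i)
\]
satisfy $\diam\Xi(\Sigma_i)\le\eps$. The lifts are open maps, so
$\partial Q_i\subset\Sigma_i$. By \ref{star}, the components of
$f^{-1}(\overline U)$ and of $f^{-1}(F)$ through the center of $\Delta_i$ both
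meet $\partial\Delta_i$. The connected set $f(\partial\Delta_i)$ therefore meets
$L$, and we fix a point $z_i\in\Sigma_i\cap\pi^{-1}(L)$.

\smallskip
\emph{Step 5: Tiles.} We call each $gQ_i$ a \emph{tile}, with \emph{rim}
$g\Sigma_i$. Suppose that two tiles $Q,Q'$ meet, while their rims
$\Sigma,\Sigma'$ do not. Then one of the tiles lies in the interior of the other.
To see this, note that the connected set $\Sigma$ misses $\partial Q'$, so either
$\Sigma\subset\intr Q'$ or $\Sigma\cap Q'=\emptyset$. In the latter case,
$Q'\subset\intr Q$. The same holds with the roles reversed. If both
$\Sigma\subset\intr Q'$ and $\Sigma'\subset\intr Q$, then $Q\cup Q'$ is open and
compact, which is impossible.

A tile is \emph{maximal} if it lies in the interior of no tile. This property is
$\Gamma$-invariant. The tiles form a locally finite family, so each of them lies
in a maximal one. By the previous paragraph, maximal tiles which meet have
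intersecting rims.

\smallskip
\emph{Step 6: The rank of the periods.} Fix $i$ with $Q_i$ maximal, let
$\xi=\Xi(z_i)$, and set
\[
    S=\{g:\|g\xi-\xi\|\le3\eps\},\qquad
    Z_{il}=\{g:gQ_i\cap Q_l\ne\emptyset\},\qquad Z=\bigcup_lZ_{il}.
\]
The set $Z$ is finite. If $g,g'\in Z_{il}$, then $g\Sigma_i$ and $g'\Sigma_i$
both meet the rim of a maximal tile containing $Q_l$. Hence
$\|g\xi-g'\xi\|\le3\eps$. Thus $Z_{il}-Z_{il}\subset S$, and $\#Z\le m'\#S$.

Let $y=\pi(z_i)\in L$. Each $x\in f^{-1}(y)\cap\spt\eta_j$ lies in some
$\Delta_l$. Then $\phi_{\nu(l)}(x)=1$, and $F_{\nu(l)}(x)=gz_i$ for some
$g\in Z_{il}$. It follows that $\sum_{g\in Z}p(gz_i)^n\ge P\eta_j(y)^n$, so
$\|\xi\|_{\ell^n(Z)}\ge\delta/2$ by \eqref{eq:onL}. Every $g\in S+S$ satisfies
$\|g\xi-\xi\|\le6\eps=\delta/4$. Lemma \ref{lem:count} now gives
\[
    \#(S+S)\le m(4/\delta)^n\,\#Z\lesssim\#S .
\]
So $S$ is finite, and by \eqref{eq:freiman} its span has dimension $\lesssim1$.
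Each $Z_{il}$ lies in a translate of $S$.

Consequently, all the sets $Z_{il}$ with $Q_i$ maximal together span a subspace
of $\R^d$ of dimension $\lesssim1$. Unless $d\lesssim1$, some non-zero linear
functional $\Lambda$ annihilates it. Let $O$ be the union of the interiors of the
maximal $Q_i$, so that $\pi(O)\supset L$. If $z$ and $gz$ both lie in $O$, then
$\Lambda(g)=0$. Therefore $\Lambda\circ h$ descends from $O$ to a primitive of
$\tau_*=\Lambda\circ\tau$ on $\pi(O)$. By Step 2, the proof is complete. \qed

\subsection{The remaining classes}

For entire maps, the next lemma follows from Theorem \ref{thm:known}~(ii).

\begin{lem}\label{lem:b1}
We have $b_1(N)\le n$.
\end{lem}

\begin{proof}
Suppose that $b_1(N)\ge d$. Then some closed $\R^d$-valued $1$-form on $N$ has
linearly independent periods $g_1,\dots,g_d$. Since $\Omega$ is simply connected,
$f$ has a lift $F$ to the period covering $\pi\colon\widehat N\to N$. Let
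$p_j=P_F\eta_j$ and $\Xi_j(z)=(p_j(gz))_{g\in\Gamma}$, so that
$\|\Xi_j(z)\|=P\eta_j(\pi(z))$.

Fix a small ball $V\subset\widehat N$, and a smooth domain $G\Subset\widehat N$
containing $V$ and all $g_iV$. We apply the Poincar\'e inequality to $p_j$ on the
translates of $G$, which have bounded overlap, and sum. By Lemma \ref{lem:P}, we
get $\int_V\|g_i\Xi_j-\Xi_j\|^n=O(1)$. Using also Lemma \ref{lem:good}~(i) and
\eqref{eq:doubling}, we find $z_j\in V$ such that $\xi_j=\Xi_j(z_j)$ satisfies
\[
    \|g_i\xi_j-\xi_j\|=O(1),\quad\|\xi_j\|=a_j+O(1),\quad
    P\eta_j'(\pi(z_j))\le D^{1/n}a_j+O(1).
\]
The multiplicity of $f$ on $A(2,3)$ is bounded, so the support $Z$ of $\xi_j$ has
at most $P\eta_j'(\pi(z_j))^n+O(1)\lesssim a_j^n$ elements for large $j$. For a
small $c>0$ independent of $j$, all $g=\sum_im_ig_i$ with integers
$|m_i|\le ca_j$ satisfy $\|g\xi_j-\xi_j\|\le\|\xi_j\|/2$. Lemma \ref{lem:count}
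gives $(ca_j)^d\lesssim a_j^n$, and hence $d\le n$.
\end{proof}

The last lemma is the argument of \cite{Pr,HeP}, carried out after filling the
hole.

\begin{lem}\label{lem:interior}
The map $H^k_c(N)\to H^k(N)$ has rank at most $\binom nk$.
\end{lem}

\begin{proof}
The map is zero for $k=0,n$. Otherwise, let $\alpha_1,\dots,\alpha_d$ be closed,
compactly supported $k$-forms which are independent in $H^k(N)$. By duality,
there are closed, compactly supported $(n-k)$-forms $\beta_l$ with
$\int\alpha_i\wedge\beta_l=\delta_{il}$. The $\beta_l$ are independent in
$H^{n-k}(N)$, so Lemma \ref{lem:b1} settles the cases $k=1,n-1$.

Let $2\le k\le n-2$. Then $H^k(\Omega)=0$, so $f^*\alpha_i=d\theta_i$ with
$\theta_i\in L^{n/k}_\loc(\Omega)$. The closed form $d(\vartheta\theta_i)$ on
$\R^n$ equals $f^*\alpha_i$ for $|x|>3$. Let $\iota_j$ be the dilation and
translation taking $B(0,1)$ to $B_j$, and set
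\[
    \alpha_{i,j}=\mu(B_j)^{-k/n}\iota_j^*d(\vartheta\theta_i),\qquad
    \mu_j=\mu(B_j)^{-1}(\iota_j^{-1})_*\mu .
\]
Define $\beta_{l,j}$ in the same way, with $n-k$ in place of $k$. We have
\[
    \int_{4B_j}|d(\vartheta\theta_i)|^{n/k}
    \lesssim O(1)+\int_N(P\eta_j')^n|\alpha_i|^{n/k}.
\]
By Lemma \ref{lem:good}~(i), the $\alpha_{i,j}$ are thus bounded in
$L^{n/k}(B(0,4))$. Likewise, the $\beta_{l,j}$ are bounded in
$L^{n/(n-k)}(B(0,4))$. After passing to a subsequence, we obtain weak limits
$\alpha_{i,\infty}$, $\beta_{l,\infty}$ and $\mu_\infty$ on $B(0,4)$, where
$\mu_\infty(\overline B(0,1))\ge1$.

For $\psi\in C_c^\infty(B(0,4),[0,1])$, Lemma \ref{lem:good}~(i) gives
\[
    \int\psi^n\alpha_{i,j}\wedge\beta_{l,j}
    =\frac{\int_N(P\psi_{B_j})^n\alpha_i\wedge\beta_l+O(1)}{\mu(B_j)}
    \longrightarrow\delta_{il}\int\psi^n\,d\mu_\infty .
\]
By the div-curl lemma \cite{IL}, if two sequences of closed forms converge weakly
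in dual Lebesgue spaces, then their wedge products converge in distributions to
the product of the limits. Hence
$\alpha_{i,\infty}\wedge\beta_{l,\infty}=\delta_{il}\mu_\infty$. In particular,
$\mu_\infty$ is absolutely continuous. At almost every point where its density is
positive, the $\alpha_{i,\infty}$ are linearly independent in $\Lambda^k\R^n$.
Thus $d\le\binom nk$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

We begin with the Great Picard theorem for contractible targets, whose statement
we repeat.

\begin{restated}{\ref{thm:great}}
Let $N$ be a contractible Riemannian $3$-manifold which is not homeomorphic to
$\R^3$. Then every quasiregular map $f\colon\Omega\to N$ has a limit
$\lim_{x\to\infty}f(x)\in N$.
\end{restated}

\begin{proof}
Suppose that $f$ has no such limit. By Lemma \ref{lem:tori}, $N$ is exhausted by
solid tori $T_i\subset\intr T_{i+1}$, which we may take to be cores containing
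$C_*$. As $N$ is contractible, we can pass to a subsequence in which each $T_i$
is null-homotopic in $T_{i+1}$. By Lemma \ref{lem:piece}, each shell
$T_{i+1}\setminus\intr T_i$ has a hyperbolic piece $M_i$. By Lemma
\ref{lem:volume}, $\vol(M_i)\to0$. But the volumes of complete hyperbolic
$3$-manifolds have a positive lower bound, by the Margulis lemma
\cite[Chapter 5]{Th}. This is a contradiction.
\end{proof}

For entire maps, we use the following observation. A non-constant quasiregular
map $f\colon\R^n\to N$ into an open manifold cannot have a limit $y\in N$ at
infinity. Otherwise $f(\R^n)\cup\{y\}$ would be compact, and
$f(\R^n)\setminus\{y\}$ would be open and closed in the connected set
$N\setminus\{y\}$. Then $N$ would be compact.

\begin{proof}[Proof of Theorem \ref{thm:little}]
If $N$ is not homeomorphic to $\R^3$, then every quasiregular map $\R^3\to N$ has
a limit in $N$ by Theorem \ref{thm:great}. By the observation above, it is
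constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:semmes}]
It is proved in \cite[Section 5]{PRW} that a non-constant quasiregular map
$\R^3\to(\S^3/\Wh,d)$ omits the point $[\Wh]$. The complement of this point is
$W$, on which $d$ is locally bilipschitz equivalent to a Riemannian metric, with
a uniform constant. As in the same section of \cite{PRW}, the map is then
quasiregular into this Riemannian manifold. This contradicts Theorem
\ref{thm:little}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
Suppose first that some $K$-quasiregular map $\Omega\to N$ has an essential
singularity. Then (i) and (ii) are Lemmas \ref{lem:b1} and \ref{lem:interior}.
Proposition \ref{prop:kernel} and (ii) give $\dim H^k_c(N)\lesssim1$ for $k=1,2$,
which is (iii) by duality.

Next, let $f\colon\R^n\to N$ be non-constant and $K$-quasiregular. If
$f|_\Omega$ has an essential singularity, we are done. If not, the observation
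above shows that $f$ is proper. Lemma \ref{lem:transfer}, applied with
$\Omega'=\R^n$ to large continua, then gives $H^k_c(N)=0$ for $1\le k\le n-1$,
and all three claims follow.
\end{proof}

We close with two comments on the scope of Theorem \ref{thm:betti}. The bound on
$b_{n-1}$ has to depend on $K$, because every finitely punctured sphere of
dimension $n\ge3$ is quasiregularly elliptic, by the constructions of Rickman
\cite{Ri85} and of Drasin and Pankka \cite{DP}. Also, the proof of Proposition
\ref{prop:kernel} uses that closed $1$-forms become exact on covering spaces. We
have no substitute for this in higher degrees, and we do not know whether
$b_k(N)$ is bounded in terms of $n$ and $K$ when $2\le k\le n-3$.

\subsection*{Statement on AI use}

The research and the writing of this article were carried out by an AI model.

\end{document}
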